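\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[]{The cubic Schr\"odinger equation on $\R^2$ with Gibbs initial data: uniqueness and invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing, Wick ordered cubic Schr\"odinger equation on the plane, with data distributed by an infinite volume $\Phi^4_2$ measure. For every value of the coupling we construct a global flow which preserves the measure. It is the limit in probability of Bourgain's periodic flows, and it gives the only stationary solution with a translation invariant law. The proof estimates the local mass of the difference of two frequency truncated solutions.
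\end{abstract}
\maketitle

\section{Introduction}

Our subject is the nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
i u_t = (1-\Delta) u + \lambda \wick{|u|^2 u}, \qquad u : \R \times \R^2 \to \mathbb{C}, \qquad \lambda > 0,
\end{equation}
with initial data drawn from its Gibbs measure, the complex $\Phi^4_2$ measure on the whole plane. The colons denote Wick ordering. A typical sample is a distribution rather than a function, and it has no decay at infinity. We show that such data have a well defined evolution for all time.\medskip

The periodic problem is well understood. Following the work of Lebowitz, Rose and Speer \cite{LRS}, Bourgain proved invariance of the Gibbs measure on the circle \cite{B94}, and then for \eqref{nls} on the two dimensional torus \cite{B96}. Deng, Nahmod and Yue \cite{DNY24} treated all higher odd powers on that torus.\medskip

In infinite volume, high frequencies arrive from arbitrarily far away, and somewhere the field is arbitrarily large. On the line, Bourgain \cite{B00} constructed the dynamics for the cubic equation, and Bringmann and Staffilani \cite{BS} reached the quintic. For KdV and mKdV there are results which use integrability \cite{KMV,FKV}. On the plane, the closest result is that of Barashkov and Laarne \cite{BL}. They obtain by compactness a weak solution of NLS which has the Gibbs law at each time. That method does not show that the solution is determined by its data, or that the periodic solutions converge. To our knowledge these questions have been open in every dimension above one.\medskip

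We answer them for \eqref{nls}. Let $\mu$ be any limit of the periodic Gibbs measures as the period tends to infinity. No smallness of $\lambda$ and no decay of correlations is assumed. We prove that there is a deterministic flow $\Phi_t$, defined $\mu$ almost everywhere, which solves \eqref{nls} and preserves $\mu$. Whenever periodic Gibbs data converge in probability to a sample $\varphi$ of $\mu$, the periodic solutions converge in probability to $\Phi_t \varphi$. See Theorem \ref{flow} in Section 5. The main step is the uniqueness statement of Theorem \ref{unique} in Section 4.\medskip

A related argument appears in the paper of Dodson, Soffer and Spencer \cite{DSS} on bounded data. There a frequency cutoff, supplied by a lattice or by smoothing the nonlinearity, gives NLS an approximately finite speed of propagation. A mass or energy localized at scale $R$ then obeys a Gronwall inequality in which the flux carries a factor $1/R$. We estimate the mass of the difference of two random solutions, as is done on the line in \cite{B00,BS}. The lattice shows the mechanism, which is that of Yudovich's uniqueness theorem \cite{Y}. Throughout, $\|X\|_r = (\E |X|^r)^{1/r}$.

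\begin{proposition}\label{lattice}
Let $\psi,\psi'$ be random solutions of $i\psi_t = -\Delta \psi + |\psi|^2\psi$ on $\mathbb{Z}^d$ whose joint law is translation invariant. Suppose $\|\psi(t,0)\|_r + \|\psi'(t,0)\|_r \le C r^{1/2}$ for all $t$ and all $r \ge 2$. If $\psi = \psi'$ at time zero, then $\psi = \psi'$ at all times.
\end{proposition}
\noindent \emph{Proof:} Let $\ell \ge 2$, and let $X, Y \ge 0$ be random variables with $\|Y\|_2 \le C e^{C\ell}$. H\"older's inequality gives
\begin{equation}\label{holder}
\E XY \le \|X\|_\ell \, (\E Y)^{1-2/\ell}\, \|Y\|_2^{2/\ell} \lesssim \|X\|_\ell \,(\E Y + e^{-\ell}).
\end{equation}
Let $m(t)$ be the expected mass per site of $w = \psi - \psi'$ in a cube of side $R$. It does not depend on $R$, while the flux through the boundary contributes $O(1/R)$ to its derivative. Letting $R \to \infty$ and using \eqref{holder},
\begin{equation}
|m'(t)| \lesssim \E (|\psi|^2 + |\psi'|^2)|w|^2 \lesssim \ell \,(m(t) + e^{-\ell}).
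\end{equation}
Thus $m(t) \le e^{(C|t|-1)\ell}$ for all $\ell$, so $m = 0$ for $|t| < 1/C$. Now repeat the argument. $\Box$\medskip

On the plane we cut off at frequency $K$ and take $\ell = \log K$. Two things go wrong. The error made by the cutoff is not small at any fixed time. Also, the truncated field has variance of order $\ell$, so the argument above gives a growth rate $\ell^2$, which is too large. We cure both by averaging in time. The error becomes a negative power of $K$, and the rate drops to $\ell \log \ell$. This is just enough, because $\int^\infty d\ell/(\ell \log \ell)$ diverges.

At frequency $N$ we average over times shorter than $1/N$, as in \cite{BGT}. During such a time a wave moves less than a unit distance. Every probabilistic estimate therefore concerns the field in one fixed ball, where it can be compared with a Gaussian field.\medskip

\noindent \textbf{Remark:} We prove uniqueness only among solutions whose law is translation invariant. We also obtain no rate of convergence for the periodic solutions, whereas \cite{BS} gives one on the line.

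\subsection{Notation.}

Let $Z$ be the complex Gaussian field on $\R^2$ with $\E Z(x)\overline{Z(y)} = (1-\Delta)^{-1}(x,y)$ and $\E Z(x) Z(y) = 0$, and let $\gamma$ be its law. Fix a smooth radial function $0 \le s \le 1$, equal to $1$ for $|\xi| \le 1$ and to $0$ for $|\xi| \ge 2$. For dyadic $N \ge 2$ set
\[
s_N(\xi) = s(\xi/N), \qquad S_N = s_N(D), \qquad P_N = S_N - S_{N/2}, \qquad u_N = S_N u.
\]
With $c_N = \E |Z_N(0)|^2 \lesssim \log N$, define
\begin{equation}
\cN_N(u) = (|u_N|^2 - 2c_N) u_N, \qquad \wick{|u_N|^4} = |u_N|^4 - 4c_N |u_N|^2 + 2c_N^2 .
\end{equation}
The free evolution is $U(t) = e^{-it(1-\Delta)}$. Our fields take values in
\[
\cX = \{ u : \la x \ra^{-5} u \in H^{-4}(\R^2) \}.
\]

A random field is called \emph{homogeneous} if its law is invariant under spatial translations. For such a field, $\|f\|_r$ means $\|f(0)\|_r$. Convolution with $h$ increases $\|f\|_r$ by at most the factor $\|h\|_{L^1}$. By the spectral theorem for the translation group, $S_N$ and $P_N$ are contractions for $\|\cdot\|_2$, and $U(t)$ is an isometry. The last fact expresses the vanishing of the flux as $R \to \infty$.

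\section{Local bounds for the Gibbs measure}

Let $L$ be a large power of $2$, and let $\gamma_L$ be the law of the $L$-periodic analogue of $Z$. The periodic Gibbs measure is
\begin{equation}
d\mu_L = \mathcal{Z}_L^{-1} e^{-V_L} d\gamma_L, \qquad V_L = \frac{\lambda}{2} \lim_{N \to \infty} \int_{[0,L]^2} \wick{|u_N|^4} dx .
\end{equation}
We regard it as a measure on $\cX$. We use the constants $c_N$ of the plane for every $L$. The periodic constants differ from them in the limit by an exponentially small amount, which affects the dynamics only through a constant phase rotation.

Call a translation invariant probability measure $\nu$ on $\cX$ \emph{regular} if there are $C_0, q < \infty$ such that
\begin{equation}\label{regular}
\int F \, d\nu \le C_0 \|F\|_{L^q(\gamma)}
\end{equation}
for every $F \ge 0$ which depends only on the field in $B(0,10)$. This is the only property of the Gibbs measure that enters our estimates. Bounds of this kind are classical for $P(\phi)_2$ fields \cite{GRS,FS}. We include a proof for the present setting.

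\begin{proposition}\label{gibbs}
The measures $\mu_L$ are regular, with constants independent of $L$. So is every weak limit of them.
\end{proposition}
\noindent \emph{Proof:} We use three known facts.

(i) \emph{Chessboard estimate} \cite{FILS}, \cite[Chapters 7 and 10]{GJ}. Tile the torus by $n = (L/32)^2$ squares of side $32$, one of them centered at the origin. The measure $\mu_L$ is reflection positive in the lines of this tiling. Hence, if $F \ge 0$ is bounded and depends on the field in one square, and $F_1, \dots, F_n$ are its reflected copies, then $(\int F d\mu_L)^n \le \int \prod F_j \, d\mu_L$.

(ii) \emph{Gaussian H\"older inequality} \cite[Theorem 1]{CDP}. Let $X_1, \dots, X_n$ be jointly Gaussian centered vectors whose covariance matrix is at most $q$ times its block diagonal part. Then $\E \prod F_j(X_j) \le \prod \|F_j(X_j)\|_q$ for $F_j \ge 0$.

(iii) \emph{Nelson's estimate} \cite[Chapter 8]{GJ}, \cite{OT}. For a unit square $Q$ and any $b > 0$, the integral of $\exp(-b\int_Q \wick{|u|^4})$ with respect to $\gamma_L$ is bounded uniformly in $L$.

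Suppose the sets $D_j$ have mutual distances at least $1/2$. Choose cutoffs $\chi_j$, equal to $1$ on $D_j$, with disjoint supports and uniformly bounded gradients. Then $\sum \|\chi_j g\|_{H^1}^2 \le q \|g\|_{H^1}^2$ for an absolute constant $q$. By duality, $\|\sum f_j\|_{H^{-1}}^2 \le q \sum \|f_j\|_{H^{-1}}^2$ when $f_j$ is supported in $D_j$. So (ii) applies, after a finite dimensional approximation, to the restrictions of the free field to the $D_j$.

Divide the unit squares of the torus into four separated families. H\"older's inequality, (ii) and (iii) give $\int e^{-2V_L} d\gamma_L \le C^n$. Jensen's inequality gives $\mathcal{Z}_L \ge C^{-n}$. If $F$ depends on the field in $B(0,10)$, then by (i), Cauchy--Schwarz and (ii),
\begin{equation}
\Big(\int F d\mu_L\Big)^n \le C^n \Big(\int \prod F_j^2 \, d\gamma_L\Big)^{1/2} \le C^n \|F\|_{L^{2q}(\gamma_L)}^n .
\end{equation}
Near $B(0,10)$, the covariances of $\gamma_L$ and $\gamma$ differ by a smooth kernel which is exponentially small together with its derivatives. For large $L$, the restriction of $\gamma_L$ to this ball therefore has a density with respect to that of $\gamma$ which is bounded in $L^2$. This gives \eqref{regular} with exponent $4q$. The inequality passes to weak limits for bounded continuous $F$, and then by density for all $F$. $\Box$\medskip

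From now on implicit constants may depend on $C_0$, $q$ and $\lambda$. By a \emph{filter of frequency $N$} we mean the kernel $h$ of $U(\sigma) S_N$ or $U(\sigma) P_N$, where $N|\sigma| \le 1/10$. The group velocity on the support of the symbol is at most $4N$. Stationary phase gives
\begin{equation}\label{speed}
\|h\|_{L^1} \lesssim 1 + N^2 |\sigma|, \qquad |\partial^\alpha h(x)| \lesssim_{\alpha,A} (N|x|)^{-A} \quad \text{for } |x| \ge 1 \text{ and all } A .
\end{equation}
This is the form in which we use finite speed of propagation. Fix $\chi \in C_c^\infty(B(0,10))$ with $0 \le \chi \le 1$ and $\chi = 1$ on $B(0,8)$.

\begin{lemma}[Transfer to the free field]\label{transfer}
Let $u$ have a regular law, and let $r \ge 2$.

(a) If $G$ is a polynomial of degree $k \le 3$ with values in a Banach space, then $\|G(\chi u)\|_r \lesssim r^{k/2} \|G(\chi Z)\|_2$.

(b) If $h$ is a filter of frequency $N$, then
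\begin{equation}\label{linear}
\|h * u\|_r \lesssim (r \log N)^{1/2}, \qquad \Big\| \sup_{|x| \le 6} |h * ((1-\chi) u)| \Big\|_r \lesssim r^{1/2} N^{-100}.
\end{equation}
When $r \ge 4$ and $r \gtrsim \log N$, the first bound also holds for $\sup_{|x| \le 6} |h * u|$.
\end{lemma}
\noindent \emph{Proof:} Part (a) follows from \eqref{regular} with $F = \|G(\chi u)\|^r$, and from Gaussian hypercontractivity, which holds for Banach space valued polynomials.

In particular $\|\la \psi, u\ra\|_r \lesssim r^{1/2} \|\psi\|_{H^{-1}}$ when $\psi$ is supported in any ball of radius $8$. Decompose $h$ with a partition of unity. The part near the origin has $H^{-1}$ norm $O((\log N)^{1/2})$, and the other parts are controlled by \eqref{speed}. This gives both bounds at each point. The second holds for all derivatives as well, so the supremum follows by Sobolev embedding. For the last statement use
\[
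\|f\|_{L^\infty} \lesssim \|f\|_{L^r}^{1-2/r} \|f\|_{W^{1,r}}^{2/r}
\]
on the ball, together with $\|\nabla h * u\|_r \lesssim N \|h * u\|_r$. $\Box$\medskip

We shall apply the lemma to polynomials in filtered fields on $B(0,6)$. One replaces $u$ by $\chi u$, applies (a), and replaces $\chi Z$ by $Z$. Since $\gamma$ is regular, both replacements are controlled by (b). We call this procedure \emph{transfer}.

\begin{lemma}[The Wick cube]\label{cube}
If $u$ has a regular law, then $\cN_K(u)$ converges in $\cX$, in every $L^r$, to a limit $\cN(u) = \wick{|u|^2u}$. The error is $O(r^{3/2}K^{-1}\log K)$. Moreover
\begin{equation}\label{cubic}
\|S_N(\cN(u) - \cN_K(u))\|_r \lesssim r^{3/2} \frac{N \log K}{K}, \qquad \|S_N \cN(u)\|_r \lesssim (r \log N)^{3/2}.
\end{equation}
\end{lemma}
\noindent \emph{Proof:} Let $\psi \in L^2$ be supported in a unit square. By Wick's theorem,
\[
\|\la \psi, \cN_{2K}(Z) - \cN_K(Z)\ra\|_2^2 \lesssim \int_{K \le \max|\xi_j| \le 4K} |\hat\psi(\xi_1 - \xi_2 + \xi_3)|^2 \prod_{j=1}^3 \frac{d\xi_j}{\la \xi_j\ra^2} \lesssim \frac{(\log K)^2}{K^2} \|\psi\|_{L^2}^2 ,
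\]
where we integrated first in the largest variable. By transfer,
\begin{equation}\label{tested}
\|\la \psi, \cN_{2K}(u) - \cN_K(u)\ra\|_r \lesssim r^{3/2} K^{-1} \log K \, \|\psi\|_{L^2}.
\end{equation}
Sum over dyadic $K$. Expanding in local Fourier series gives the convergence in $\cX$. Cutting the kernel of $S_N$ into unit squares gives the first bound in \eqref{cubic}. The second follows from the first with $K = N$, since $\|\cN_N(u)\|_r \lesssim (r\log N)^{3/2}$ by \eqref{linear}. $\Box$\medskip

A \emph{homogeneous solution} is a random element $u$ of $C(\R;\cX)$ with the following properties. Its law is invariant under spatial translations. The law of $u(t)$ is regular, with constants independent of $t$. Finally, almost surely and in the sense of distributions,
\begin{equation}\label{integral}
u(t) = u(0) - i \int_0^t \big( (1-\Delta) u(t') + \lambda \cN(u(t')) \big) dt' .
\end{equation}
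For such a solution, Duhamel's formula, \eqref{speed} and \eqref{cubic} give
\begin{equation}\label{free}
\|\Pi u(t+\sigma) - U(\sigma) \Pi u(t)\|_r \lesssim |\sigma| (1 + N^2|\sigma|) (r \log N)^{3/2},
\end{equation}
where $\Pi = S_N$ or $P_N$, and $N |\sigma| \le 1/10$.

\section{The regularized equation}

In the rest of the paper $K = 2^{2^n}$ with $n$ large, and $\ell = \log K$. If $u$ is a homogeneous solution, then
\begin{equation}\label{regeq}
i \partial_t u_K = (1-\Delta) u_K + \lambda \cN_K(u) + \lambda e_K, \qquad e_K = S_K \cN(u) - \cN_K(u).
\end{equation}
At a fixed time we only know that $\|e_K\|_2 \lesssim \ell^{3/2}$. However, $e_K$ oscillates.

\begin{proposition}\label{error}
For $|t - t_0| \le 1$,
\begin{equation}
\Big\| \int_{t_0}^t U(t-t') e_K(t') \, dt' \Big\|_2 \lesssim K^{-1/10}.
\end{equation}
\end{proposition}
\noindent \emph{Proof:} Set $K' = K^{9/8}$ and $\tau = K^{-3/2}$, and let $\mathcal{E}(v) = S_K \cN_{K'}(v) - \cN_K(v)$. By \eqref{cubic}, $\|e_K - \mathcal{E}(u)\|_2 \lesssim K^{-1/8}\ell$. By \eqref{linear} and \eqref{free} with $r = 6$,
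\[
\|\mathcal{E}(u(t'+\sigma)) - \mathcal{E}(U(\sigma) u(t'))\|_2 \lesssim K^{-3/4} \ell^{5/2}, \qquad 0 \le \sigma \le \tau .
\]
Cut $[t_0,t]$ into intervals of length $\tau$. A shorter leftover interval contributes $O(\tau \ell^{3/2})$. Since $U$ is an isometry, it suffices to prove, for every $v$ with a regular law, that
\begin{equation}\label{avg}
\|\mathcal{A}(v)\|_2 \lesssim K^{-1/8} \ell^{3/2}, \qquad \mathcal{A}(v) = \frac1\tau \int_0^\tau U(-\sigma) \mathcal{E}(U(\sigma) v) \, d\sigma .
\end{equation}

The frequencies of $\mathcal{E}$ are at most $6K$, so $U(-\sigma)$ may be replaced by the filter $U(-\sigma)S_{8K}$. By \eqref{speed} we may restrict this filter to $|x| \le 1$. Transfer then reduces \eqref{avg} to the case $v = Z$, with an error $O(K^{-10})$.

The variable $\mathcal{A}(Z)(0)$ is a third order Wiener chaos, and
\begin{equation}\label{variance}
\|\mathcal{A}(Z)\|_2^2 \lesssim \int_{|\xi_j| \le 2K'} \frac{|m|^2}{\la \tau \Omega\ra^2} \prod_{j=1}^3 \frac{d\xi_j}{\la \xi_j \ra^2},
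\end{equation}
where
\[
m = s_K(\xi_1 - \xi_2 + \xi_3) \prod_j s_{K'}(\xi_j) - \prod_j s_K(\xi_j), \qquad \Omega = 2(\xi_1 - \xi_2)\cdot(\xi_3 - \xi_2).
\]
Let $\Lambda = K^{7/8}$. There are three regions.

If $|\xi_2| \ge \Lambda$, write $\Omega = 2|\xi_2 - \frac{\xi_1 + \xi_3}{2}|^2 - \frac12|\xi_1 - \xi_3|^2$. In two dimensions this gives $\int \la \tau\Omega\ra^{-2} d\xi_2 \lesssim \tau^{-1}$. So the $\xi_2$ integral in \eqref{variance} is $O(\tau^{-1}\Lambda^{-2}) = O(K^{-1/4})$.

If $|\xi_2| < \Lambda$ and $|\xi_1|, |\xi_3| \ge 2\Lambda$, then $\Omega$ is affine in $\xi_1$ with slope at least $2\Lambda$. The integral of $|\xi_1|^{-2} 1_{|\xi_1| \ge \Lambda}$ over any line is $O(\Lambda^{-1})$. So the $\xi_1$ integral is again $O(\tau^{-1}\Lambda^{-2})$.

Otherwise $|\xi_2| < \Lambda$ and, say, $|\xi_3| < 2\Lambda$. Then $m = s_K(\xi_1 - \xi_2 + \xi_3) - s_K(\xi_1)$, so $|m|^2 \lesssim (\Lambda/K)^2 = K^{-1/4}$.

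Each remaining integration costs a factor $\ell$. This proves \eqref{avg}. $\Box$

\section{Uniqueness}

\begin{theorem}\label{unique}
Let $u$ and $u'$ be homogeneous solutions whose joint law is translation invariant. If $u(0) = u'(0)$ almost surely, then $u = u'$ almost surely.
\end{theorem}
\noindent \emph{Proof:} Let $w = u_K - u_K'$. Fix an interval $I$ of length $|I| \le 1$, with an endpoint $t_0$, and set
\begin{equation}
\delta = \sup_{t \in I} \|w(t)\|_2 + K^{-1/20}.
\end{equation}
By \eqref{linear}, $\|w\|_4 \lesssim \ell^{1/2}$. We can therefore apply \eqref{holder} whenever $Y$ is quadratic in $w$, and the term $e^{-\ell} = K^{-1}$ is negligible compared with $\delta^2$.

Subtracting the equations \eqref{regeq}, we find $w = y + z$, where
\begin{equation}
i y_t = (1-\Delta) y + F, \qquad y(t_0) = w(t_0), \qquad F = \lambda(\cN_K(u) - \cN_K(u')).
\end{equation}
By Proposition \ref{error}, $\|z(t)\|_2 \lesssim K^{-1/10} \le K^{-1/20}\delta$. Pointwise,
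\begin{equation}\label{F}
|F| \lesssim (|u_K|^2 + |u_K'|^2 + \ell)\,|w| .
\end{equation}
So \eqref{holder} and \eqref{linear} give $\|F\|_2 \lesssim \ell^2 \delta$. Consequently, for $t$ and $t + \sigma$ in $I$,
\begin{equation}\label{wfree}
\|w(t+\sigma) - U(\sigma) w(t)\|_2 \lesssim (\ell^2 |\sigma| + K^{-1/20})\,\delta .
\end{equation}
The expected mass per unit area satisfies $\frac{d}{dt}\|y\|_2^2 = 2\, \mathrm{Im}\, \E\, \bar y F$. Therefore
\begin{equation}\label{mass}
\sup_I \|y\|_2^2 \le \|w(t_0)\|_2^2 + C \int_I \E (|u_K|^2 + |u_K'|^2) |w|^2 \, dt + C \ell |I| \delta^2 .
\end{equation}
The two solutions now appear in separate terms, so we need no further information about their joint law. We claim that
\begin{equation}\label{key}
\int_I \E |u_K|^2 |w|^2 \, dt \lesssim \big(|I|\, \ell \log \ell + \ell^{-1}\big) \delta^2 ,
\end{equation}
and likewise for $u'$.

\subsection{Time average of the potential.}

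Let $M$ be the dyadic number in $[\ell^{30}, 2\ell^{30})$, and put $u^\sharp = u_K - u_M$. Let $k(x) = M^2 k_1(Mx)$, where $k_1 \ge 0$ is smooth, is supported in $B(0,1)$, and has integral one. Let $Jf = f - k * f$. Since $|u^\sharp w| = |\bar u^\sharp w|$,
\begin{equation}
\E |u_K|^2 |w|^2 \lesssim \E |u_M|^2 |w|^2 + \E |k * (\bar u^\sharp w)|^2 + \E |J(\bar u^\sharp w)|^2 = A + B + C .
\end{equation}

\noindent \textbf{Term A:} By \eqref{holder} and \eqref{linear},
\begin{equation}\label{A}
A \lesssim \|u_M\|_{2\ell}^2\, \delta^2 \lesssim \ell \log M \, \delta^2 \lesssim \ell \log \ell \, \delta^2 .
\end{equation}

\noindent \textbf{Term B:} By Cauchy--Schwarz, $|k * (\bar u^\sharp w)|^2 \le (k * |u^\sharp|^2)(k * |w|^2)$. For the free field, $k * |Z^\sharp|^2$ has mean $O(\ell)$, and its variance is at most
\[
C \int_{|\xi|, |\xi'| \ge M} \frac{|\hat k(\xi - \xi')|^2}{|\xi|^2 |\xi'|^2} \, d\xi \, d\xi' \lesssim \|k\|_{L^2}^2 \int_{|\xi| \ge M} \frac{d\xi}{|\xi|^4} \lesssim 1 .
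\]
Transfer, applied to $k * |u^\sharp|^2$ minus this mean, gives $\|k * |u^\sharp|^2\|_\ell \lesssim \ell$. By \eqref{holder},
\begin{equation}\label{B}
B \lesssim \ell \, \delta^2 .
\end{equation}

\noindent \textbf{Term C:} This is the only term for which we need the time average. Fix $\theta \in C_c^\infty(B(0,1))$ with $\theta \ge 0$ and $\int \theta = 1$, and let
\begin{equation}
Q(f,f';g,g') = \int \theta \; J(\bar f g) \; \overline{J(\bar f' g')} \, dx .
\end{equation}
This is the integral of $\bar f(x) g(x) f'(x') \bar g'(x')$ against a signed measure on $B(0,2) \times B(0,2)$ of total variation at most $4$. By homogeneity, $C = \E\, Q(u^\sharp, u^\sharp; w, w)$.

Let $\E_Z$ denote the average over an independent copy of $Z$. Since $\E_Z |Z^\sharp(x)|^2 \lesssim \ell$,
\begin{equation}\label{mean}
\E \, \E_Z Q(Z^\sharp, Z^\sharp; w, w) \lesssim \ell \, \delta^2 .
\end{equation}
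It remains to estimate the difference. Write $u^\sharp = \sum_{M < N \le K} P_N u$ and $w = \sum_{M \le N \le 2K} P_N w$, with the convention from here on that $P_M = S_M$. The difference becomes a sum of $O(\ell^4)$ terms $\E\, \mathcal{Q}(u(t); w(t), w(t))$, where
\begin{equation}
\mathcal{Q}(v; g, g') = Q(P_{N_1} v, P_{N_2} v; P_{N_3} g, P_{N_4} g') - \E_Z Q(P_{N_1} Z, P_{N_2} Z; P_{N_3} g, P_{N_4} g') .
\end{equation}
Fix one of these terms, and set
\begin{equation}\label{tau}
H = \max_j N_j, \qquad \tau = \ell^{-10} H^{-1} .
\end{equation}
Note that $\tau \le \ell^{-40}$. Define a bounded operator $T(v)$ on $L^2(\R^2)$ by
\begin{equation}\label{T}
\la T(v) g, g' \ra = \frac1\tau \int_0^\tau \mathcal{Q}(U(\sigma) v; U(\sigma) g, U(\sigma) g') \, d\sigma .
\end{equation}

We compare the true evolution on $[t, t+\tau] \subset I$ with the free one. Let $0 \le \sigma \le \tau$ and $M \le N \le H$. By \eqref{linear} and \eqref{free},
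\[
\|P_N u(t+\sigma)\|_{2\ell} \lesssim \ell, \qquad \|P_N u(t+\sigma) - U(\sigma) P_N u(t)\|_{2\ell} \lesssim \ell^3 (\tau + H^2 \tau^2) \lesssim \ell^{-17} .
\]
By \eqref{wfree} and \eqref{speed}, for $|x| \le 2$,
\[
\|P_N w(t+\sigma, x) - (U(\sigma) P_N \chi w(t))(x)\|_2 \lesssim (\ell^2 \tau + K^{-1/20} + M^{-100})\, \delta \lesssim \ell^{-17} \delta .
\]
Replace the factors in $\mathcal{Q}$ one at a time, using \eqref{holder} at each step. We obtain
\begin{equation}\label{compare}
\Big| \frac1\tau \int_t^{t+\tau} \E\, \mathcal{Q}(u; w, w) \, dt' \Big| \lesssim \ell^{-15} \delta^2 + \E \, \|T(u(t))\|_{\mathrm{op}} \|\chi w(t)\|_{L^2}^2 .
\end{equation}

The law of $Z$ is invariant under $U(\sigma)$, so $T(Z)$ has mean zero. In the Appendix we prove the Gaussian bound
\begin{equation}\label{gauss}
\big\| \, \|T(Z)\|_{\mathrm{op}} \big\|_2 \lesssim \ell^{-9} .
\end{equation}
The operator $T(v)$ is a quadratic polynomial in two filtered fields on $B(0,2)$, and the norm of its quadratic part is bounded by the product of their suprema. By Lemma \ref{transfer}(b), replacing $v$ by $\chi v$ changes it by $O(\ell^{2} M^{-100})$ in $L^\ell$, both for $v = u(t)$ and for $v = Z$. So transfer gives
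\[
\big\| \, \|T(u(t))\|_{\mathrm{op}} \big\|_\ell \lesssim \ell^{-8}.
\]
By \eqref{holder}, the right side of \eqref{compare} is $O(\ell^{-8}\delta^2)$.

Cover $I$ by intervals of length $\tau$. On a shorter leftover interval use the crude bound $|\E\, \mathcal{Q}| \lesssim \ell^2 \delta^2$. Summing over the $O(\ell^4)$ terms and recalling \eqref{mean},
\begin{equation}\label{C}
\int_I C \, dt \lesssim (|I|\, \ell + \ell^{-1})\, \delta^2 .
\end{equation}
Together with \eqref{A} and \eqref{B}, this proves \eqref{key}.

\subsection{Iteration.}

From \eqref{mass}, \eqref{key} and the bound on $z$,
\[
\delta^2 \lesssim \|w(t_0)\|_2^2 + K^{-1/10} + (|I|\, \ell \log \ell + \ell^{-1})\, \delta^2 .
\]
Take $|I| = c/(\ell \log \ell)$ with $c$ small, and $K$ large. The last term can be absorbed, and
\begin{equation}
\delta \le C_1 \big(\|w(t_0)\|_2 + K^{-1/20}\big),
\end{equation}
with $C_1 \ge 2$ independent of $K$. Apply this on $\lfloor \ell/(50 \log C_1) \rfloor$ consecutive intervals. The total loss is at most $K^{1/50}$, and the total time is at least $c_1/\log \ell$ for some $c_1 > 0$.

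Write $K_n = 2^{2^n}$ and $m_n(t) = \|S_{K_n}(u - u')(t)\|_2$. Since $\log \ell \le n$, we have shown that for all large $n$,
\begin{equation}\label{step}
m_n(t_0) \le K_n^{-1/20} \quad \Longrightarrow \quad m_n(t) \le K_n^{-1/40} = K_{n-1}^{-1/20} \quad \text{for } |t - t_0| \le \frac{c_1}{n} .
\end{equation}
Also $m_{n-1} \le m_n$, because $S_{K_{n-1}} = S_{K_{n-1}} S_{K_n}$. So the conclusion of \eqref{step} is its hypothesis one level down.

Start from $m_n(0) = 0$ and descend to a fixed large level $j$. This gives
\[
m_j(t) \le K_j^{-1/20} \qquad \text{for } |t| \le c_1 \sum_{i = j+1}^n \frac1i .
\]
The harmonic series diverges, so on letting $n \to \infty$ the bound holds for every $t$. As $m_j(t)$ is nondecreasing in $j$, it vanishes identically. Hence $u(t) = u'(t)$ almost surely for each $t$, and the theorem follows by continuity in time. $\Box$

\section{Construction of the flow}

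We recall the periodic result of Bourgain \cite{B96}; see \cite{OT} for the formulation with Wick powers. For each $L$ there is a flow $\Phi^L_t$, defined $\mu_L$ almost everywhere, which commutes with translations and preserves $\mu_L$. Its trajectories are continuous in $H^{-\epsilon}$ of the torus and satisfy \eqref{integral}. (The period is $2\pi$ in these references. Other periods only rescale the coefficients.) By Proposition \ref{gibbs}, $\Phi_t^L \varphi$ with $\varphi$ distributed by $\mu_L$ is a homogeneous solution, with constants independent of $L$.

\begin{theorem}\label{flow}
Let $\lambda > 0$. The measures $\mu_L$ are tight on $\cX$. Let $\mu$ be their weak limit along any sequence $L_n \to \infty$ for which it exists. Then there is a measurable map $\varphi \mapsto (\Phi_t \varphi)_{t \in \R}$ from $\cX$ to $C(\R;\cX)$ with the following properties.

(a) For $\mu$ almost every $\varphi$, $\Phi_t \varphi$ is a global solution of \eqref{nls} with initial value $\varphi$.

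(b) Each $\Phi_t$ preserves $\mu$. For all $t, t'$ we have $\Phi_{t+t'} = \Phi_t \Phi_{t'}$ almost everywhere, and $\Phi_t$ commutes almost everywhere with each translation.

(c) Every homogeneous solution $u$ with initial law $\mu$ satisfies $u(t) = \Phi_t u(0)$ for all $t$, almost surely.

(d) If $\varphi_n$ has law $\mu_{L_n}$ and $\varphi_n \to \varphi$ in $\cX$ in probability, then for every $T < \infty$,
\begin{equation}
\sup_{|t| \le T} \|\Phi^{L_n}_t \varphi_n - \Phi_t \varphi\|_{\cX} \to 0 \quad \text{in probability}.
\end{equation}
\end{theorem}
\noindent \emph{Proof:} Let $u_L$ be the periodic solution with Gibbs data. Let $\cX'$ be the space of all $u$ with $\la x\ra^{-2} u \in H^{-3}$, which embeds compactly in $\cX$. By Lemma \ref{transfer} and \eqref{tested}, the fields $u_L(t)$, $\Delta u_L(t)$ and $\cN(u_L(t))$ have second moments in $\cX'$ which are bounded uniformly in $t$ and $L$. Hence
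\[
\E \|u_L(t) - u_L(t')\|_{\cX'}^2 \lesssim |t - t'|^2 .
\]
By Kolmogorov's criterion the laws of $u_L$ are tight on $C(\R;\cX)$. In particular the $\mu_L$ are tight.

Let $\mathbf{P}$ be a limit point of these laws along $L_n$. It is translation invariant, and its marginal at each time is $\mu$, which is regular. The map $\cN_K$ is continuous on $\cX$, and $\cN_K \to \cN$ uniformly in $L$ by Lemma \ref{cube}. So \eqref{integral} passes to the limit, and $\mathbf{P}$ is the law of a homogeneous solution.

We now use the argument of Yamada and Watanabe \cite{YW}. Let $\mathbf{P}'$ be the law of any homogeneous solution with initial law $\mu$. Disintegrate both laws with respect to the initial value, and form the coupling
\[
\int \mathbf{P}_\varphi \otimes \mathbf{P}'_\varphi \; d\mu(\varphi).
\]
Disintegrations are unique almost everywhere. Hence $\varphi \mapsto \mathbf{P}_\varphi$ and $\varphi \mapsto \mathbf{P}'_\varphi$ commute almost everywhere with each translation, and the coupling is translation invariant. By Theorem \ref{unique} it is concentrated on the diagonal. Thus, for almost every $\varphi$, the measures $\mathbf{P}_\varphi$ and $\mathbf{P}'_\varphi$ are the same point mass. We call its atom $(\Phi_t \varphi)_{t \in \R}$.

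This proves (a) and (c), the invariance of $\mu$, and the commutation with translations. The group law follows by applying (c) to the solution $t \mapsto \Phi_{t+t'}\varphi$.

For (d), write $\Phi \varphi$ for the whole trajectory. The triples $(\varphi, \Phi \varphi, \Phi^{L_n} \varphi_n)$ are tight. Every limit in law has the form $(\varphi, \Phi \varphi, u)$, where $u$ is a homogeneous solution with $u(0) = \varphi$. By (c), $u = \Phi \varphi$. So the distance from $\Phi^{L_n} \varphi_n$ to $\Phi \varphi$ in $C([-T,T];\cX)$ tends to zero in law, and therefore in probability. $\Box$\medskip

\noindent \textbf{Remark:} Data $\varphi_n$ as in (d) always exist, by Skorokhod's theorem. If the $\mu_L$ have several limit points, the theorem applies to each of them.

\section{Appendix: The Gaussian operator bound}

Here we prove \eqref{gauss}. Random matrix estimates of this type go back to \cite{B96}. The next lemma is a case of the random tensor estimate of Deng, Nahmod and Yue \cite{DNY22}. We recall its standard derivation from the noncommutative Khintchine inequality.\medskip

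\noindent {\bf Lemma A.} \emph{Let $\zeta$ be complex white noise on $\R^2$, and let $\Theta(\eta,\eta',\xi,\xi')$ be square integrable. Let $T$ be the operator on $L^2(\R^2)$ with kernel $\int \Theta(\eta,\eta',\xi,\xi') \wick{\overline{\zeta(\xi)} \zeta(\xi')} d\xi \, d\xi'$. Suppose that $\Theta$ has norm at most $\epsilon$ as the kernel of an operator on $L^2$, for each of the four groupings}
\[
\eta \to (\eta',\xi,\xi'), \qquad (\eta,\xi,\xi') \to \eta', \qquad (\eta,\xi) \to (\eta',\xi'), \qquad (\eta,\xi') \to (\eta',\xi).
\]
\emph{Then for every $p \ge 2$,}
\[
\big\| \, \|T\|_{\mathrm{op}} \big\|_2 \lesssim p \, \epsilon^{1-2/p} \|\Theta\|_{L^2}^{2/p}.
\]

\noindent \emph{Proof:} Subtract an independent copy of $T$ built from $\zeta'$, use Jensen's inequality, and rotate $(\zeta,\zeta')$ by $\pi/4$. This reduces the lemma to the case in which the two noises in the kernel are independent.

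Let $\mathfrak{S}_p$ be the Schatten class. For independent standard Gaussians $g_n$, the noncommutative Khintchine inequality \cite{LP}, \cite[Section 9.8]{P} states that
\[
\Big\| \sum g_n A_n \Big\|_{L^p(\mathfrak{S}_p)} \lesssim p^{1/2} \max\Big\{ \big\| \big(\textstyle\sum A_n^* A_n\big)^{1/2} \big\|_{\mathfrak{S}_p}, \ \big\| \big(\textstyle\sum A_n A_n^*\big)^{1/2} \big\|_{\mathfrak{S}_p} \Big\}.
\]
The two terms are the norms of the column and the row with entries $A_n$. Apply the inequality once for each noise. This bounds $\|T\|_{L^p(\mathfrak{S}_p)}$ by $Cp$ times the largest $\mathfrak{S}_p$ norm of the four groupings. Each of these is at most $\epsilon^{1-2/p} \|\Theta\|_{L^2}^{2/p}$, by interpolation between the operator and Hilbert--Schmidt norms. $\Box$\medskip

\noindent \emph{Proof of \eqref{gauss}:} Write $\hat Z(\xi) = \la \xi\ra^{-1} \zeta(\xi)$. In \eqref{T}, let $\xi, \xi', \eta, \eta'$ be the frequencies of the factors with indices $N_1, N_2, N_3, N_4$. All of them are at most $2H$. Set
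\[
a = \eta - \xi, \qquad a' = \eta' - \xi', \qquad \kappa = a - a' .
\]
The integral in $x$ produces $\hat\theta(-\kappa)$. The symbol of $J$ is $O(\min(1,|a|/M))$. The average in $\sigma$ produces a factor $O(\la \tau\Omega\ra^{-1})$, where
\[
\Omega = |\eta|^2 - |\xi|^2 - |\eta'|^2 + |\xi'|^2 = 2a \cdot (\xi - \xi') + O(H|\kappa|) .
\]
Since $\tau H \le 1$, the kernel $\Theta$ of $T(Z)$ satisfies
\begin{equation}\label{kernel}
|\Theta| \lesssim \la \kappa\ra |\hat\theta(-\kappa)| \, G(a,\xi,\xi'), \qquad G = \frac{\min(1,|a|/M)}{\la \tau a \cdot (\xi - \xi')\ra} \cdot \frac{1_{|\xi| \le 2N_1} 1_{|\xi'| \le 2N_2}}{N_1 N_2} .
\end{equation}
In particular $\|\Theta\|_{L^2} \lesssim K^4$.

Let $N = \max(N_1,N_2)$, so that $N \ge M$. If $H \ge 100N$, then $|\eta|$ or $|\eta'|$ is at least $H/2$. Hence $|a| \ge H/8$ or $|\kappa| \ge H/8$. The part of $\Theta$ with $|\kappa| \ge H/8$ has $L^2$ norm $O(H^{-10})$ and may be discarded. So when $H \ge 100N$ we may insert the factor $1_{|a| \ge H/8}$ in $G$.

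Fix $\kappa$. In the four groupings, freeze respectively the variable $\eta$, $\eta'$, $\eta - \xi$, or $\eta + \xi'$. Each frozen quantity is determined by either group of variables. Apply Cauchy--Schwarz in $(\xi,\xi')$, then in the frozen variable, and finally integrate in $\kappa$. All four operator norms are bounded by a constant times
\begin{equation}\label{sup}
\sup_{v \in \R^2} \ \max_{\epsilon_1, \epsilon_2 \in \{0,1\}} \Big( \int G(v - \epsilon_1 \xi - \epsilon_2 \xi', \xi, \xi')^2 \, d\xi \, d\xi' \Big)^{1/2} .
\end{equation}
The integral is, up to a constant, the average of
\begin{equation}\label{integrand}
\min(1,|a|/M)^2 \, \la \tau a \cdot (\xi - \xi')\ra^{-2}
\end{equation}
over two discs. By symmetry we may assume $N_1 = N$. We fix $\xi'$ and show that the average over $|\xi| \le 2N$ is $O(\ell^{10}/M)$. Recall that $\tau^{-1} = \ell^{10} H$.

Suppose first that $\epsilon_1 = 0$. Then $a$ does not depend on $\xi$, and the phase $a \cdot (\xi - \xi')$ is affine with slope $|a|$. The average of \eqref{integrand} is at most
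\[
\frac{C \min(1,|a|/M)^2}{\tau |a| N} \lesssim \frac{\ell^{10} H}{N \max(|a|,M)} .
\]
If $H < 100N$, this is $O(\ell^{10}/M)$. Otherwise $|a| \ge H/8$, and it is $O(\ell^{10}/N)$.

Now suppose that $\epsilon_1 = 1$, so that $a = v' - \xi$ with $v'$ fixed. The phase equals a constant minus $|\xi - \frac{v' + \xi'}{2}|^2$. Hence the integral of \eqref{integrand} over $\xi \in \R^2$ is $O(\tau^{-1})$. If $H < 100N$, the average is $O(\ell^{10} H/N^2) = O(\ell^{10}/N)$. If $H \ge 100N$, the condition $|a| \ge H/8$ forces $|v'| \ge H/10$. The derivative of the phase in the direction of $v'$ is then at least $|v'| - 6N \ge H/25$ throughout the disc. The average is $O((\tau H N)^{-1}) = O(\ell^{10}/N)$.

Since $M \ge \ell^{30}$, the quantity \eqref{sup} is $O(\ell^{-10})$. Lemma A with $p = \ell$ and $\epsilon = C\ell^{-10}$ now gives \eqref{gauss}, because $K^{1/\ell} = e$. $\Box$

\end{document}
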